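\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\def\R{{\mathbb R}}
\def\LL{{\cal L}}
\def\KK{{\cal K}}
\def\EE{{\cal E}}
\def\DD{{\cal D}}
\def\g{{\mathfrak g}}
\def\fn{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fv{{\mathfrak v}}
\def\fw{{\mathfrak w}}
\def\fz{{\mathfrak z}}
\def\fs{{\mathfrak s}}
\def\ft{{\mathfrak t}}
\def\eps{\varepsilon}
\def\vs{\varsigma}
\def\pair#1#2{\langle#1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Spectral multipliers for sub-Laplacians with two generators on Lie groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\LL=-X_1^2-X_2^2$ be a sub-Laplacian on a Lie group of polynomial growth of dimension $n\geq7$. We prove that the H\"ormander--Mihlin theorem for $\LL$ has the Euclidean threshold $n/2$ if and only if the Lie algebra has an abelian ideal of codimension one. On every other group the threshold is at least $(n+1)/2$. For $n\geq12$ it is at least $(3n-11)/2$, which is optimal up to an additive constant. The classification also holds for $n=5$, and for $n=6$ with one possible exception.
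\end{abstract}

\section{Introduction}

A Littlewood--Paley theory rests on a multiplier theorem, and the strength of that theorem is measured by the number of derivatives it requires. We begin with $\R^n$. Fix an even $\varphi\in C^\infty(\R)$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$, and put $\psi(\mu)=\varphi(\mu/4)-\varphi(\mu)$. For $s>0$ and a function $m$ on $[0,\infty)$ set
\[
\|m\|_{[s]}=|m(0)|+\sup_{t>0}\|\psi\,m(t\,\cdot)\|_{C^s}.
\]
The \emph{threshold} $\vs(\LL)$ of a nonnegative self-adjoint operator $\LL$ is the infimum of the numbers $s$ such that
\begin{equation}\label{mih}
\|m(\LL)\|_{L^p\to L^p}\leq C_{p,s}\|m\|_{[s]}
\end{equation}
for all $m$ and all $p\in(1,\infty)$. The following is classical (see \cite{H}).

\begin{theo}[H\"ormander--Mihlin]
The threshold of the Laplacian on $\R^n$ is $n/2$.
\end{theo}

Now let $\LL$ be a sub-Laplacian on a connected Lie group $G$ of polynomial volume growth. Denote by $n$ the topological dimension, by $d$ the local dimension and by $D$ the dimension at infinity. Alexopoulos \cite{A} proved a multiplier theorem with $\vs(\LL)\leq\max\{d,D\}/2$, extending the results of Christ \cite{C} and Mauceri and Meda \cite{MaMe} on stratified groups. Furioli, Melzi and Veneruso \cite{FMV} built on it the Littlewood--Paley decomposition and the Besov spaces of $\LL$. In the other direction, $\vs(\LL)\geq n/2$ by Martini, M\"uller and Nicolussi Golo \cite{MMN}.

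M\"uller and Stein \cite{MS} and Hebisch \cite{He} discovered that $\vs(\LL)=n/2$ on the Heisenberg groups, and it has since been a central problem to decide when this equality holds. Most of the work concerns groups of step two (see \cite{MM} and its references), where Yang \cite{Y} has recently found a counterexample. In higher step, Han and Yang \cite{HY} proved the equality on the Engel group, even with an $L^2$ Sobolev norm in place of $C^s$.

Here we answer the question for sub-Laplacians with two generators, with no assumption of nilpotency and no bound on the step. Call a Lie algebra \emph{almost abelian} if it has an abelian ideal of codimension one.

\begin{theo}\label{main}
Let $\LL=-X_1^2-X_2^2$ be a sub-Laplacian on a connected Lie group $G$ of polynomial growth, with Lie algebra $\g$ of dimension $n\geq5$. If $n=6$, assume that the tangent cone of $\LL$ is not the maximal unipotent subgroup of the split group $G_2$.
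\begin{itemize}
\item[i)] If $\g$ is almost abelian, then $\vs(\LL)=n/2$.
\item[ii)] Otherwise $\vs(\LL)\geq(n+1)/2$. If moreover $n\geq12$, then $\vs(\LL)\geq(3n-11)/2$.
\end{itemize}
For every $n\geq5$ there is an operator in case ii) with $\vs(\LL)\leq(3n-5)/2$.
\end{theo}

Thus the Euclidean threshold is a property of the Lie algebra, and a rare one. It holds on the model filiform groups and on the Mautner group. It fails for every generating pair of every compact semisimple group of dimension greater than six.

The heart of the paper is Proposition \ref{lower}. It shows that on a stratified group with two generators which is not almost abelian, a wave of spectral frequency $\lambda$ can have Euclidean frequency $\lambda^3$ or more and still travel a distance of order one. Such a wave splits into many packets, which follow different abnormal curves. Propagation along abnormal curves has been studied in the Martinet and Engel cases \cite{Mo}, \cite{CL}, \cite{B}. To handle all groups at once we use energy estimates instead of a parametrix. We show that the packets move by a conservation argument in the spirit of Mazur's inequality \cite{Ma}. They separate because there are abnormal curves of corank one, a fact due to Day and Zelenko \cite{DZ}, of which we give a short direct proof in our setting.

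Section \ref{upper} contains the upper bounds. Sections \ref{abn} and \ref{packets} give the general lower bound. Section \ref{cartan} treats the five-dimensional Cartan group, for which that bound is too weak. Theorem \ref{main} is proved in Section \ref{class}.

\section{Notation and preliminaries}

We identify $E\in\g$ with a left-invariant vector field and write $\tilde E$ for the corresponding right-invariant field. We put $\tilde\LL=-\tilde X_1^2-\tilde X_2^2$ and $\nabla u=(X_1u,X_2u)$. Rotating the pair $X_1,X_2$ does not change $\LL$. Convolution is $f*h(g)=\int f(y)h(y^{-1}g)\,dy$, so $m(\LL)$ commutes with convolution on the left and with each $\tilde E$. The letters $c,C$ denote positive constants which may vary from line to line. A quantity is \emph{negligible} if it decays faster than every power of the large parameter under consideration.

We use the following known facts. Polynomial growth implies that $G$ is unimodular and that each $\ad E$ has purely imaginary spectrum \cite{G}. The heat kernel $p_t$ has Gaussian bounds, and $\|\nabla p_t\|_1\leq Ct^{-1/2}$ for all $t>0$ (\cite{Sa}, \cite{VSC}). The kernel of $\cos(t\sqrt\LL)$ is supported in the ball $|g|\leq|t|$ of the control distance \cite{Me}, and for even $F$
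\begin{equation}\label{cos}
F(\sqrt\LL)=\frac1{2\pi}\int\hat F(t)\cos(t\sqrt\LL)\,dt .
\end{equation}
On a stratified group, $p_t$ is a Schwartz function and $e^{it\LL}$ preserves the Schwartz space, by the weighted kernel estimates of \cite{FMV}. On such a group, every product $X^I$ of $|I|$ generators satisfies \cite{F}
\begin{equation}\label{fol}
\|X^Iu\|_2\leq C_I\|\LL^{|I|/2}u\|_2 .
\end{equation}

Both halves of Theorem \ref{main} use the following form of finite propagation speed.

\begin{lem}\label{speed}
Let $u(t)=\cos(t\sqrt\LL)f$, with $f$ in the domain of all powers of $\LL$, and let $\EE=|\partial_tu|^2+|\nabla u|^2$. Let $\Psi$ be a real locally Lipschitz function with $|\nabla\Psi|\leq1$ on a set ${\cal R}$, and $|\nabla\Psi|\leq M$ on $\supp u(s)$ for $0\leq s\leq t$. Then
\[
\int_{\Psi\geq t+1}\EE(t)\leq\int_{\Psi>0}\EE(0)+M\int_0^t\int_{G\setminus{\cal R}}\EE(s)\,ds .
\]
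\end{lem}
\begin{proof}
Put $\chi(r)=\min\{1,r_+\}$. The derivative in $s$ of $\int\chi(\Psi-s)\EE(s)$ is
\[
-\int\chi'(\Psi-s)\big(\EE+2\,{\rm Re}\,(\overline{\partial_su}\,\nabla u\cdot\nabla\Psi)\big).
\]
The expression in brackets is nonnegative on ${\cal R}$ and at least $-M\EE$ elsewhere.
\end{proof}

Let $V_j$ be the span of the brackets of $X_1,X_2$ of length at most $j$. The \emph{tangent cone} of $\LL$ is the stratified group $G_0$ with Lie algebra $\g_0=\bigoplus V_j/V_{j-1}$. It has dimension $n$ and carries the sub-Laplacian $\LL_0=-X_1^2-X_2^2$. The next lemma is a standard transplantation, in the manner of \cite{KST}.

\begin{lem}\label{contr}
If $F\in C_c^\infty(\R)$ and $1<p<\infty$, then
\[
\|F(\LL_0)\|_{L^p\to L^p}\leq\liminf_{r\to0}\|F(r^2\LL)\|_{L^p\to L^p}.
\]
\end{lem}
\begin{proof}
Take exponential coordinates on $G$ in a basis adapted to the spaces $V_j$, and dilate those of degree $j$ by $r^{-j}$. The rescaled bracket tends to that of $\g_0$. Hence the coefficients of $r^2\LL$ tend to those of $\LL_0$, and the normalized Haar density tends to $1$, locally uniformly. For $f\in C_c^\infty(G_0)$, the function $\cos(t\sqrt{\LL_0})f$ is smooth with compact support. By Duhamel's formula its $L^2$ distance from $\cos(tr\sqrt\LL)f$ tends to $0$. By \eqref{cos}, $\pair{F(r^2\LL)f}{h}\to\pair{F(\LL_0)f}{h}$ for $f,h\in C_c^\infty(G_0)$, and the claim follows.
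\end{proof}

For elements $X,U$ of a Lie algebra we always write $U_j=(\ad X)^jU$.

\begin{lem}\label{brack}
Either all the $U_j$ commute, or there is $k\geq0$ such that $Z=[U_k,U_{k+1}]\neq0$ and
\begin{equation}\label{rel}
[U_i,U_j]=0\quad(i+j\leq2k),\qquad[U_i,U_j]=(-1)^{k-i}Z\quad(i+j=2k+1).
\end{equation}
\end{lem}
\begin{proof}
Let $l$ be the least value of $i+j$ for which some bracket is nonzero. Applying $\ad X$ to the relations of level $l-1$ gives $[U_{i+1},U_j]=-[U_i,U_{j+1}]$. So the brackets of level $l$ agree up to alternating signs. If $l$ were even, one of them would be $[U_{l/2},U_{l/2}]=0$.
\end{proof}

\begin{lem}\label{cone}
If $n\geq5$ and $\g_0$ is almost abelian, then $\g$ is almost abelian.
\end{lem}
\begin{proof}
Choose a basis $X,U$ of $V_1$ with $U$ in the abelian ideal of $\g_0$. In $\g$ we then have $V_j=\spn\{X,U_0,\dots,U_{j-1}\}$ and $[U_i,U_j]\in V_{i+j+1}$.

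We first show that $\ad U$ is nilpotent. It preserves $V_j$ for $j\geq2$. Its spectrum is imaginary, so it acts as zero on each $V_j/V_{j-1}$, $j\geq3$, these spaces being at most one-dimensional. The map $E\mapsto[E,U_2]$ from $V_2$ to the line $V_4/V_3$ is nonzero, since $n\geq5$. It vanishes on $U$, and on $[U,V_2]$ by the Jacobi identity. Thus $\ad U$ has the eigenvalue $0$ on the plane $V_2/\R U$. The other eigenvalue is real, so it is $0$ as well.

The quotient of $\g$ by its radical is compact. Hence $U$ lies in the radical, and therefore in the nilradical. So the ideal $\fn$ generated by $U$ is nilpotent. It does not contain $X$: otherwise $\g=\R U+[\g,\g]$ would be nilpotent, hence of dimension one.

Suppose that the $U_j$ do not commute, and let $k,Z$ be as in Lemma \ref{brack}. Then $Z\in V_{2k+2}\cap\fn$, so $Z=\sum_{j\leq l}c_jU_j$ with $l\leq2k+1$ and $c_l\neq0$. By \eqref{rel}, $[U_{2k+1-l},Z]=\pm c_lZ$, which contradicts the nilpotency of $\fn$. Hence the $U_j$ span an abelian ideal of codimension one.
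\end{proof}

\section{Almost abelian groups}\label{upper}

Suppose that $\g$ has an abelian ideal $\fn$ of codimension one and, for the moment, that $G$ is simply connected. After a rotation, $\LL=-X^2-U^2$ with $U\in\fn$. Fix $r>0$. In the coordinates $\exp(y)\exp(rxX)$, $y\in\fn$, we take $dy\,dx$ as Haar measure, and
\[
r^2\LL=-\partial_x^2-(\gamma(x)\cdot\nabla_y)^2,\qquad\gamma(x)=r\,e^{rx\ad X}U .
\]
The Fourier transform in $y$ turns this operator into $H_\xi=-\partial_x^2+P_\xi^2$, where $P_\xi=\xi\cdot\gamma$. No constant in this section depends on $r$.

The function $P_\xi$ solves a differential equation of order $n-1$ with constant coefficients and imaginary characteristic roots. It is nonzero for $\xi\neq0$, because the $U_j$ span $\fn$. The Tur\'an--Nazarov inequality \cite{N} states that, for an interval $I$ and a set $E\subset I$ of positive measure,
\begin{equation}\label{naz}
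\sup_I|P_\xi|\leq(C|I|/|E|)^{n-2}\sup_E|P_\xi| .
\end{equation}
The constant does not depend on the roots, so multiple roots are covered by a limit.

\begin{lem}\label{barrier}
Let $J$ be an interval of length $2$ with $\sup_J|P_\xi|\geq\Lambda\geq1$. For each $l$ there is $C_l$ such that
\[
\int_J\big(|v|^2+|v'|^2+P_\xi^2|v|^2\big)\leq C_l\Lambda^{-l}\sum_{j\leq C_l}\|H_\xi^jv\|_2^2 .
\]
\end{lem}
\begin{proof}
Let $J'$ be the double of $J$ and $\rho=\Lambda^{-1/(n-1)}$. By \eqref{naz}, $|P_\xi|\geq c/\rho$ on at least half of each subinterval of $J'$ of length $\rho$. By Poincar\'e's inequality, for real $\chi\in C_c^\infty(J')$,
\[
c\rho^{-2}\|\chi v\|_2^2\leq\|(\chi v)'\|_2^2+\|P_\xi\chi v\|_2^2={\rm Re}\,\pair{\chi^2v}{H_\xi v}+\|\chi'v\|_2^2 .
\]
Thus $\|v\|_{L^2(J_1)}\leq C\rho\,(\|v\|_{L^2(J_2)}+\|H_\xi v\|_{L^2(J_2)})$ whenever $J_1\Subset J_2\subset J'$. Iteration bounds $v$ and $H_\xi v$ near $J$ by any power of $\rho$. The displayed identity then bounds $v'$ and $P_\xi v$.
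\end{proof}

Fix an even function $\beta$ with $\hat\beta\in C_c^\infty(-1,1)$ and with no zero in $[-2,2]$. Let $\kappa$ be the kernel of $\beta(r\sqrt\LL)$.

\begin{prop}\label{band}
Let $T\geq2$ be a power of $2$. Let $F$ be even, with $\supp\hat F\subset[-T,T]$ and $\|F\|_\infty+\|F\|_2\leq1$. Then $K=F(r\sqrt\LL)\kappa$ satisfies $\|K\|_1\leq C_\eps T^{n/2+\eps}$ for every $\eps>0$.
\end{prop}
\begin{proof}
{\bf Step 1.}\quad For dyadic $\ell\in[1,T]$ consider the Euclidean norm
\[
N_\ell(\xi)=\Big(\ell^{-1}\int_{-\ell}^\ell P_\xi^2\Big)^{1/2}.
\]
Let $N_\ell^*$ be its dual norm and $\omega_\ell$ the volume of its unit ball. By \eqref{naz}, $N_\ell(\xi)$ is comparable to the supremum of $|P_\xi|$ on any subinterval of $[-5\ell,5\ell]$ of length $\ell$. Hence $N_\ell\sim N_{2\ell}$ and $cT^{-C}\omega_1\leq\omega_\ell\leq C\omega_1$. Also $N_\ell^*(\gamma(x))$ is at most $C$ for $|x|\leq5\ell$, and at most $CT^C$ for $|x|\leq T+1$. Put
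\[
S_\ell=\{|x|\leq5\ell,\ N_\ell^*(y)\leq CT\},\qquad\text{so that}\quad|S_\ell|\leq CT^n/\omega_\ell .
\]
By finite propagation speed, $\supp K\subset S_T$. We may therefore discard any term whose $L^2$ norm is a negligible multiple of $\omega_1^{1/2}$. In this proof we call such terms negligible.

The partial Fourier transform $\hat\kappa_\xi=\beta(\sqrt{H_\xi})\delta_0$ is supported in $[-1,1]$. Since $|v(0)|\leq\|(1+H_\xi)^{1/2}v\|_2$, we have $\|H_\xi^j\hat\kappa_\xi\|_2\leq C_j$. Lemma \ref{barrier} improves this to
\begin{equation}\label{kap}
\|H_\xi^j\hat\kappa_\xi\|_2\leq C_{j,l}(1+N_1(\xi))^{-l}.
\end{equation}

Let $\Lambda=T^{\eps/n}$. We split $\kappa$, and accordingly $K$, by the partition
\[
1=\big[1-\varphi(N_1/\Lambda)\big]+\sum_{\ell<T}\big[\varphi(N_\ell/\Lambda)-\varphi(N_{2\ell}/\Lambda)\big]+\varphi(N_T/\Lambda).
\]
The first piece is negligible by \eqref{kap}. Call the others $\kappa_\ell$ and $K_\ell$, $1\leq\ell\leq T$. Plancherel's theorem gives $\|K_\ell\|_2^2\leq C\Lambda^{n-1}\omega_\ell$, so
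\[
\|K_\ell\|_{L^1(S_\ell)}\leq C\Lambda^{(n-1)/2}T^{n/2}.
\]
There are $O(\log T)$ pieces, and $\|\hat F\|_1\leq CT^{1/2}$. By \eqref{cos}, it remains to prove that $u=\cos(tr\sqrt\LL)\kappa_\ell$ is negligible outside $S_\ell$, for $\ell<T$ and $0\leq t\leq T$.

{\bf Step 2.}\quad The frequencies of $u$ satisfy $N_\ell(\xi)\sim\Lambda$. For each of them there are points $x_\pm\in\pm[3\ell,4\ell]$ with $|P_\xi(x_\pm)|\geq c\Lambda$. Apply Lemma \ref{barrier} to $\hat u_\xi$ and $\partial_t\hat u_\xi$. It shows that the energy of $\hat u_\xi$ in $[x_\pm-1,x_\pm+1]$ is negligible at all times. This energy bounds the flux through the two intervals, and initially there is no energy beyond them. Integrating in $t$ and $\xi$, we find that the energy of $u$ in $\{|x|>5\ell\}$ is negligible.

The function $\kappa_\ell$ is the convolution in $y$ of $\kappa$ with a Schwartz function adapted to the ellipsoid $N_\ell^*\leq1/\Lambda$. By \eqref{kap}, $\kappa_\ell$ and $r\nabla\kappa_\ell$ are therefore negligible on $\{N_\ell^*(y)>C\}$. Apply Lemma \ref{speed} to $r^2\LL$, with $\Psi=N_\ell^*(y)/C-1$ and ${\cal R}=\{|x|\leq5\ell\}$. It shows that the energy in $\{\Psi\geq T+1\}$ is negligible too. So $\partial_tu$ is negligible outside $S_\ell$, and an integration in $t$ gives the same for $u$.
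\end{proof}

\begin{theo}\label{pos}
Let $G$ be connected, of polynomial growth and of any dimension $n\geq2$, with $\g$ almost abelian, and let $\LL=-X_1^2-X_2^2$. If $s>n/2$, then \eqref{mih} holds for $1<p<\infty$, and $m(\LL)$ is of weak type $(1,1)$ whenever $\|m\|_{[s]}<\infty$.
\end{theo}
\begin{proof}
Let $\|m\|_{[s]}\leq1$. For dyadic $r$ write
\[
m(\mu)\psi(r^2\mu)=F(r\sqrt\mu)\,\beta(r\sqrt\mu)\,e^{-r^2\mu},
\]
where $F$ is even, supported in $[-2,2]$ and bounded in $C^s$. Then $F=\sum_TF_T$, with $\supp\hat F_T\subset[-T,T]$ and $\|F_T\|_\infty+\|F_T\|_2\leq CT^{-s}$.

The kernel of $(F_T\beta)(r\sqrt\LL)$ is supported in $|g|\leq r(T+1)$. By Proposition \ref{band} its $L^1$ norm is at most $CT^{n/2+\eps-s}$. This remains true if $G$ is not simply connected, since the kernel is the push-forward of the kernel on the universal cover. By the heat kernel bounds, the kernel $M_r$ of $m(\LL)\psi(r^2\LL)$ therefore satisfies, for $0<\alpha<s-n/2$,
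\[
\int(1+|g|/r)^\alpha|M_r(g)|\,dg\leq C,\qquad\|\nabla M_r\|_1\leq C/r .
\]
Summing over $r$ gives H\"ormander's integral condition in the usual way (see \cite{A}), and the Calder\'on--Zygmund theorem applies.
\end{proof}

The same method shows that the factor $3/2$ in Theorem \ref{main} cannot be increased.

\begin{prop}\label{example}
For $n\geq5$, let $\g$ have the basis $X,U_0,\dots,U_{n-3},Z$, with nonzero brackets $[X,U_j]=U_{j+1}$ for $j<n-3$ and $[U_0,U_1]=Z$. On the corresponding stratified group, $\LL=-X^2-U_0^2$ satisfies $\vs(\LL)\leq(3n-5)/2$.
\end{prop}
\begin{proof}
It suffices to prove Proposition \ref{band} with exponent $(3n-5)/2+\eps$, and by homogeneity we may take $r=1$. Use coordinates $h\exp(y)\exp(xX)$, where $h$ lies in the Heisenberg group generated by $U_0,U_1$ and $y=\sum_{j\geq2}y_jU_j$. The $y$-component of the field $U_0$ is $\gamma(x)=\sum_{j\geq2}x^jU_j/j!$. After a Fourier transform in $y$, the field $U_2$ acts as multiplication by $iP_\xi$, where now $P_\xi=\xi\cdot\gamma''$.

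Define $N_\ell$, $\omega_\ell$ and $K_\ell$ from this polynomial, so that $\omega_\ell\sim\prod_{j=2}^{n-3}\ell^{2-j}$. Estimate \eqref{kap} holds because $\kappa$ is a Schwartz function. If $N_\ell(\xi)\sim\Lambda$, then $|P_\xi|\geq c\Lambda$ on a subinterval of $\pm[3\ell,4\ell]$ of length $c$. The energy there is negligible by \eqref{fol}, applied to the powers of $U_2$.

Step 2, with $\Psi=\max_j|y_j|/(C\ell^j)-1$, now confines $K_\ell$ to the region $|y_j|\leq CT\ell^j$. The pair $(h,x)$ lies in a ball of radius $T+1$ of the Engel group, whose measure is $O(T^7)$. Up to negligible terms, the square of the $L^1$ norm of each piece is thus at most
\[
C\Lambda^{n-4}\,\omega_\ell\,T^7\prod_{j=2}^{n-3}T\ell^j\leq C\Lambda^{n-4}\,T^7(T\ell^2)^{n-4}\leq C\Lambda^{n-4}\,T^{3n-5}.\qedhere
\]
\end{proof}

\section{Abnormal curves}\label{abn}

In this section and the next, $G$ is stratified with two generators, $n\geq5$, and $\g=\bigoplus\g_j$ is not almost abelian. Write $\LL=-X^2-U^2$, rotating so that $[U,U_1]=0$ if $\dim\g_3=1$. Let $k$ and $Z$ be given by Lemma \ref{brack}. Then $k=0$ if and only if $\dim\g_3=2$. By \eqref{rel}, $\g_j=\R U_{j-1}$ for $2\leq j\leq2k+2$, and $0\neq Z\in\g_{2k+3}$. Hence
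\begin{equation}\label{indep}
n\geq2k+4,\qquad\text{and}\quad U_0,\dots,U_{k+2},Z\ \text{ are linearly independent.}
\end{equation}

We put $Y=U_k$ and
\[
\fa=\spn\{U_0,\dots,U_{k-1}\},\quad\fb=\fa+\R Y,\quad\fv=\fb+\R X,\quad\fn=\R U+[\g,\g].
\]
The subgroups $A=\exp\fa$ and $B=\exp\fb$ are abelian, and $\fa$ commutes with $U_{k+1}$ and $Z$. Let $x:G\to\R$ be the homomorphism with $Xx=1$ and $Ux=0$.

For $\eta\in\g^*$ and $E\in\g$ set $h_E(g)=\eta(\Ad_gE)$, so that $E'h_E=h_{[E',E]}$. Write $b=h_{U_{k+1}}$. The function $h_Y$ is right $B$-invariant, $b$ is right $A$-invariant, and
\[
Xh_Y=b,\qquad Yb=h_Z .
\]

Let $\eta$ be close to a covector which vanishes on $U_{k+1}$ but not on $Z$. Near the identity $e$, the set $\Sigma_\eta=\{b=0\}$ is then a hypersurface, and it meets each coset of $B$ along one coset of $A$. Since $\Ad_aX\in X+\fb$ for $a\in A$, the values of $X$ on $\Sigma_\eta$ project to a well-defined vector field $W_\eta$ on $G/B$ near $eB$, with $W_\eta x=1$.

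The trajectory of $W_\eta$ through $eB$ is the projection of the analytic curve $g(s)$ in $\Sigma_\eta$ given by
\begin{equation}\label{curve}
g^{-1}g'=X+qY,\qquad q=-h_{U_{k+2}}/h_Z,\qquad g(0)=\exp(y_0Y)\in\Sigma_\eta .
\end{equation}
Let $\fs(\eta)\subset\fn$ be the span of the spaces $\Ad_{g(s)}\fb$. By analyticity it does not depend on the interval in which $s$ varies. If $\eta$ vanishes on $\fb$, then it vanishes on $\fs(\eta)$. Indeed, along the curve $h_Y'=b=0$, and $h_{U_j}'=h_{U_{j+1}}$ for $j<k$.

The next lemma is, in substance, a special case of the theorem of Day and Zelenko \cite{DZ} that rank two distributions with five-dimensional cube have maximal class.

\begin{lem}\label{corank}
There is $\xi_0\in\g^*$, vanishing on $\g_1\oplus\dots\oplus\g_{2k+2}$, such that $\xi_0(Z)=1$ and $\fs(\xi_0)$ is a hyperplane of $\fn$.
\end{lem}
\begin{proof}
Let $\mathbb K$ be the field of rational functions in indeterminates $q_0,q_1,\dots$, with the derivation $\partial q_i=q_{i+1}$. On $\fn\otimes\mathbb K$ consider the derivation $\nabla=\partial+\ad(X+q_0Y)$, and put $Y_j=\nabla^jU$. Thus $Y_j=U_j$ for $j\leq k+1$, and $Y_{k+2}=U_{k+2}+q_0Z$.

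Let $\partial_i=\partial/\partial q_i$ and $\partial_{-1}=\ad Y$, so that $[\partial_i,\nabla]=\partial_{i-1}$ for $i\geq0$. For $i\geq-1$ we have
\begin{equation}\label{jets}
\partial_iY_j=0\quad(j<i+k+2),\qquad\partial_iY_{i+k+2}=Z,\qquad\partial_iY_{i+k+3}=(i+2)\nabla Z .
\end{equation}
For $i=-1$ this follows from \eqref{rel} and $\nabla Z=[Y_k,Y_{k+2}]$. The other cases follow by induction from $\partial_iY_j=\nabla\partial_iY_{j-1}+\partial_{i-1}Y_{j-1}$.

Let $l$ be the least index such that $Y_l$ lies in $\ft=\spn_{\mathbb K}\{Z,Y_0,\dots,Y_{l-1}\}$. By \eqref{indep}, $l\geq k+3$. Apply $\partial_{l-k-3}$ to the linear relation that expresses $Y_l$. By \eqref{jets} we get $\nabla Z\in\ft$, so $\ft$ is invariant under $\nabla$. It is also invariant under $\partial_i$ for large $i$. Taking commutators with $\nabla$, it is invariant under all $\partial_i$, $i\geq-1$. Hence $\ft=\ft_0\otimes\mathbb K$, where $\ft_0$ is a real subspace containing $\fb$ and invariant under $\ad Y$ and $\ad X$.

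Let ${\mathfrak l}$ be the subalgebra generated by $X$ and $Y$. Then $\R X+\ft_0$ contains $\fa+{\mathfrak l}$. The latter space is invariant under $\ad X$ and $\ad Y$, and $\fa$ is abelian, so it is a subalgebra. As it contains $X$ and $U$, it equals $\g$. Therefore $\ft_0=\fn$.

We may thus give the $q_i$ real values for which $Z,Y_0,\dots,Y_{l-1}$ is a basis of $\fn$. Define $\eta$ by $\eta(Z)=1$, $\eta(X)=0$ and $\eta(Y_j)=0$ for $j<l$. Along the curve \eqref{curve}, the $j$-th derivative of $\Ad_{g(s)}U$ at $0$ is $Y_j$ evaluated at $q_i=q^{(i)}(0)$, and $\eta$ annihilates it. By \eqref{jets}, the equations $\eta(Y_j)=0$, $j<l$, determine successively all the $q_i$ that occur in them. So these derivatives are the chosen vectors $Y_j$, and $\fs(\eta)$ is a hyperplane.

Finally, replace $\eta$ by $\eta\circ\Ad_a$ with $a\in A$. This preserves the values of $\eta$ on $\fv$, $U_{k+1}$ and $Z$. The new trajectory is the projection of $a^{-1}g(s)a$, so $\fs(\eta)$ is replaced by $\Ad_a^{-1}\fs(\eta)$. By \eqref{rel}, $\Ad_{\exp(tU_i)}$ fixes $U_j$ for $j\leq2k-i$ and adds $\pm tZ$ to $U_{2k+1-i}$. Using $i=k-1,\dots,0$ in turn, we make $\eta$ vanish on $U_{k+2},\dots,U_{2k+1}$.
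\end{proof}

For $\eta$ near $\xi_0$ and $g$ near $e$, let $\Gamma_\eta(g)$ be the point where the trajectory of $W_\eta$ through $gB$ meets $\{x=0\}$. In a chart of that slice, $\Gamma_\eta$ is a right $B$-invariant map into $\R^{n-k-2}$, smooth in $(g,\eta)$.

\begin{prop}\label{geom}
There are a neighbourhood $O$ of $e$ and a closed cube $\KK$ centred at $\xi_0$, on which $\eta(Z)>0$, with the following properties.
\begin{itemize}
\item[i)] There are smooth maps $\Gamma'_\eta$ on $O$ such that $|\Gamma'_\eta-\Gamma_\eta|+|\nabla\Gamma'_\eta|\leq C|h_Y|$, uniformly for $\eta\in\KK$.
\item[ii)] For each $s_*>0$ there is $C$ such that, if $g\in O$, $|x(g)|\geq s_*$ and $\delta>0$, then
\[
\big|\{\eta\in\KK:\ \|\eta|_{\fv}\|\leq\delta,\ |\Gamma_\eta(g)-\Gamma_\eta(e)|\leq\delta\}\big|\leq C\delta^{n-1}.
\]
\end{itemize}
\end{prop}
\begin{proof}
i) We have $U\Gamma_\eta=0$, and $X\Gamma_\eta=0$ on $\Sigma_\eta$. So $X\Gamma_\eta=b\,c_\eta$ with $c_\eta$ smooth. Put $\Gamma'_\eta=\Gamma_\eta-h_Yc_\eta$. Since $Xh_Y=b$ and $Uh_Y=0$, we get $\nabla\Gamma'_\eta=-h_Y\nabla c_\eta$.

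ii) For $\eta\in\KK\cap\fv^\perp$ let $\Phi_s(\eta)=g(s)B$, with $g$ as in \eqref{curve}. If $\KK$ is small, $\fs(\eta)$ is a hyperplane of $\fn$, by Lemma \ref{corank} and semicontinuity. We claim that there is $s_0>0$ such that the kernel of $d\Phi_{s_1}(\eta)$ on $\fv^\perp$ is $\R\eta$ for $0<|s_1|\leq s_0$. The proof uses the positivity of the second variation along short regular abnormal curves (compare \cite{LS}, \cite{AS}).

Let a dot denote the derivative in a direction $\dot\eta\in\fv^\perp$. The field $J=\dot gg^{-1}$ satisfies $J'=\dot q\Ad_gY$ and $J(0)=\dot y_0Y$. Put
\[
y(s)=\dot y_0+\int_0^s\dot q,\qquad P=(\Ad_gY)'=\Ad_gU_{k+1},\qquad Q(s)=\int_0^syP .
\]
Integrating by parts, $J=y\Ad_gY-Q$. Differentiating the identities $\eta(P)=0$ and $\eta(\Ad_gE)=0$, $E\in\fb$, gives
\begin{equation}\label{var}
h_Z\,y=\eta([Q,P])-\dot\eta(P),\qquad\dot\eta(\Ad_gE)=-\eta([J,\Ad_gE]).
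\end{equation}

Suppose that $d\Phi_{s_1}\dot\eta=0$. Then $J(s_1)$ and $Q(s_1)$ lie in the abelian algebra $\Ad_{g(s_1)}\fb$. By the second equation in \eqref{var}, $\dot\eta(Q(s_1))=0$. Multiply the first equation by $y$ and integrate. This gives
\[
\Big|\int_0^{s_1}h_Z\,y^2\Big|=\Big|\int_0^{s_1}y\,\eta([Q,P])\Big|\leq C|s_1|\,\Big|\int_0^{s_1}y^2\Big| .
\]
Since $h_Z$ is close to $1$, for small $s_0$ this forces $y=0$, and so $J=0$, between $0$ and $s_1$. By \eqref{var}, $\dot\eta$ then annihilates $\fs(\eta)$, so it is a multiple of $\eta$. This proves the claim.

Shrink $O$ so that $|x|\leq s_0$ on it. For $s_*\leq|s|\leq s_0$, the map $\Phi_s$ has rank $n-k-3$ at every point of $\KK\cap\fv^\perp$. By compactness, the preimage of a ball of radius $C\delta$ has measure $O(\delta^{n-k-3})$. If $\eta$ belongs to the set in ii), its projection to $\fv^\perp$ is mapped by $\Phi_{x(g)}$ to within $C\delta$ of $gB$. The remaining $k+2$ coordinates of $\eta$ are $O(\delta)$, and ii) follows.
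\end{proof}

\section{Wave packets and lower bounds}\label{packets}

We keep the assumptions of Section \ref{abn} and put
\begin{equation}\label{nu}
\nu=\tfrac12\big[(k+1)^2+(2k+3)(n-2k-4)\big].
\end{equation}

\begin{prop}\label{lower}
Let $1<p<2$ and $\nu'<\nu$. For large $\lambda$ there are $F_\lambda\in C_c^\infty(\R)$ such that $\|F_\lambda\|_{[s]}\leq C_s\lambda^s$ for all $s>0$, and
\[
\|F_\lambda(\LL)\|_{L^p\to L^p}\geq c\,\lambda^{\nu'(2/p-1)}.
\]
\end{prop}
\begin{proof}
We identify $G$ with $\g$ through the exponential map. Let $\fz=\bigoplus_{j\geq2k+3}\g_j$, and let $E_1,\dots,E_n$ consist of $X,U_0,\dots,U_{2k+1}$ and a homogeneous basis of $\fz$. Put
\[
R=\lambda^{2k+3},\qquad w_i=\min\{\deg E_i,2k+3\},\qquad D_\lambda E_i=\lambda^{w_i}E_i,\qquad{\sf m}=(\det D_\lambda)^{-1/2}.
\]
Fix a small $\eps>0$ and $\chi\in C_c^\infty(\g)$ equal to $1$ near $0$. Constants in exponents do not depend on $\eps$. There are five steps.

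\medskip
{\bf Step 1.}\quad We construct two functions on a limit group. Transport the bracket of $\g$ by $D_\lambda$. The result is a polynomial in $1/\lambda$. Its limit keeps $[E_i,E_j]$ if $\deg E_i+\deg E_j\leq2k+3$, and replaces it by $0$ otherwise. In the limit group $G_\infty$ the subspace $\fz$ is central. The elements $X,U$ generate a stratified direct factor of $G_\infty$, with a complement contained in $\fz$. Let $p_s$ be the heat kernel of this factor.

We regard $\fz^*$ as the annihilator of $\g_1\oplus\dots\oplus\g_{2k+2}$. Choose a nonzero real $a\in C_c^\infty(\fz^*)$ supported in the interior of $\KK\cap\fz^*$. View its inverse Fourier transform $\check a$ as a measure on $\fz$, and put $\phi_s=\check a*p_s$. For $s>0$ this is a Schwartz function on $G_\infty$, and $\LL\phi_s=\tilde\LL\phi_s=-\partial_s\phi_s$.

On $G_\infty$ consider the symmetric left-invariant operator
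\[
\Omega=\sum_{j=0}^{2k+2}(-1)^jU_jU_{2k+2-j}-2(-1)^kZX .
\]
It commutes with $X$, because the resulting sum telescopes. It commutes with $U$ too: by \eqref{rel} the commutator of $U$ with the sum is $-2(-1)^kZU_1$, while $[U,ZX]=-ZU_1$. We claim that
\begin{equation}\label{current}
\pair{X\phi_1}{\Omega\phi_1}\neq0 .
\end{equation}

Let $I(s)=\pair{x\phi_s}{\Omega\phi_{2-s}}$ for $0\leq s\leq2$. Since $[\LL,x]=-2X$, we have $I'(s)=-2\pair{X\phi_s}{\Omega\phi_{2-s}}$. This is constant in $s$, because $\tilde\LL$ commutes with $X$ and $\Omega$. Now $x\check a=0$, so $I(0)=0$ and
\[
I(2)=\pair{[\Omega,x]\phi_2}{\check a}=\pm2\pair{Z\phi_1}{\phi_1}.
\]
This is nonzero, since $\eta(Z)>0$ on $\supp a$. So \eqref{current} holds.

\medskip
{\bf Step 2.}\quad We show that a fixed fraction of a wave on $G$ moves away from $e$. Define
\[
f=f_0=\big(\chi(\lambda^{-\eps}\cdot)\,\phi_1\big)\circ D_\lambda,\qquad f_1=\big(\chi(\lambda^{-\eps}\cdot)\,\Omega\phi_1\big)\circ D_\lambda .
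\]
The cutoff changes each Schwartz seminorm negligibly. The invariant fields of the rescaled group differ from those of $G_\infty$ by fields with polynomial coefficients of size $O(1/\lambda)$. Therefore, for $j=0,1$,
\begin{gather*}
\|X^If_j\|_2\leq C_I\lambda^{|I|}{\sf m},\qquad\|(\LL-\tilde\LL)f_j\|_2\leq C\lambda{\sf m},\\
\|xf_j\|_2\leq C\lambda^{-1}{\sf m},\qquad|\pair{Xf_0}{f_1}|\geq c\lambda{\sf m}^2 .
\end{gather*}
Let $u_j(t)=e^{it\LL/\lambda}f_j$. The two bounds in the first line hold for $u_j(t)$ at all times. From $\partial_t(xu_j)=i\lambda^{-1}\LL(xu_j)+2i\lambda^{-1}Xu_j$ we obtain
\[
\|xu_1(t)\|_2\leq C(t+\lambda^{-1}){\sf m},\qquad\frac d{dt}\pair{xu_0}{u_1}=\frac{2i}\lambda\pair{Xu_0}{u_1}.
\]
Since $X$ commutes with $\tilde\LL$,
\[
\frac d{dt}\pair{Xu_0}{u_1}=-\frac i\lambda\Big(\pair{(\LL-\tilde\LL)u_0}{Xu_1}+\pair{Xu_0}{(\LL-\tilde\LL)u_1}\Big)=O(\lambda{\sf m}^2).
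\]
So $|\pair{xu_0(\tau)}{u_1(\tau)}|\geq c\tau{\sf m}^2$ for each small fixed $\tau>0$ and large $\lambda$. Split this integral at $|x|=c_1\tau$ and use the bound on $xu_1$. We get
\[
\|u_0(\tau)\|_{L^2(S)}\geq c_1{\sf m},\qquad S=\{|x|\geq c_1\tau\},
\]
with $c_1>0$ independent of $\tau$.

Choose $M$ so large that $\|f-\varphi(M^{-2}\lambda^{-2}\LL)f\|_2\leq c_1{\sf m}/4$. Then fix $\tau$ so small that, with $t_0=3M\tau$, the control ball of radius $3t_0$ lies in $O$. Put
\[
F_\lambda(\mu)=e^{i\tau\mu/\lambda}\varphi(M^{-2}\lambda^{-2}\mu).
\]
Then $\|F_\lambda\|_{[s]}\leq C_s\lambda^s$ and $\|F_\lambda(\LL)f\|_{L^2(S)}\geq\frac34c_1{\sf m}$. By \eqref{cos} and integration by parts,
\begin{equation}\label{sub}
F_\lambda(\LL)=\int\vartheta(t)\cos(t\sqrt\LL)\,dt,\qquad\|\vartheta\|_1\leq C\lambda^C,\qquad\int_{|t|>t_0}|\vartheta|\ \text{ negligible.}
\end{equation}

\medskip
{\bf Step 3.}\quad We decompose the wave into packets and bound each of them. Let $\Xi$ be the set of $\xi\in R\KK$ such that
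\begin{equation}\label{shell}
|\xi(E_i)|\leq\rho_i:=\lambda^\eps\max\{R^{1/2},\lambda^{w_i}\}\qquad\text{for }E_i\notin\fz .
\end{equation}
Take $a_1\in C_c^\infty(\fz^*)$ supported in $\KK$ and equal to $1$ on $\supp a$. Put
\begin{gather*}
\omega(\xi)=a_1(\xi|_\fz/R)\prod_{E_i\notin\fz}\varphi(\xi(E_i)/\rho_i),\qquad\theta_\xi(y)=\chi(R^{1/2}y)e^{i\xi(y)},\\
\theta=(2\pi)^{-n}\int\omega(\xi)\theta_\xi\,d\xi=\chi(R^{1/2}\cdot)\,\check\omega .
\end{gather*}
Then $\supp\omega\subset\Xi$ and $\|\theta\|_1\leq C$. Up to a negligible error, $D_\lambda$ carries the measure $\theta\,dy$ to the product of $\check a_1$ with an approximate identity in the remaining variables. Since $\check a_1*\phi_1=\phi_1$, it follows that $\|\theta*f-f\|_2=o({\sf m})$. Hence $v=F_\lambda(\LL)(\theta*f)$ satisfies
\begin{equation}\label{mass}
\|v\|_{L^2(S)}\geq\tfrac12c_1{\sf m},\qquad|v|\leq C\int_\Xi|v_\xi|\,d\xi,\qquad v_\xi=F_\lambda(\LL)(\theta_\xi*f).
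\end{equation}

Fix $\xi\in\Xi$ and put $u_\xi(t)=\cos(t\sqrt\LL)(\theta_\xi*f)$. All estimates below are uniform in $\xi$. Call \emph{admissible} any product $\DD$ of the operators
\[
\lambda^{-1}X,\qquad\lambda^{-1}U,\qquad\Theta_i=R^{-1/2}\big(\tilde E_i-i\xi(E_i)\big).
\]
Let $\fw=\bigoplus_{j\geq k+2}\g_j$, an ideal complementary to $\fv$, and set
\[
{\sf A}=R^{-(k+2)/2}\prod_{E_i\in\fw}\lambda^{-w_i},\qquad{\sf V}=R^{-(n-k-2)/2}\prod_{E_i\in\fv}\lambda^{-w_i}.
\]

In $\DD(\theta_\xi*f)$ the left-invariant factors fall on $f$, and the $\Theta_i$ fall on $\theta_\xi$. The field $\tilde E_i-\partial_i$ vanishes at $0$ and $|\xi|\leq CR$. So each $\Theta_i$ preserves the form of $\theta_\xi$, with $\chi$ replaced by a function in a bounded subset of $C_c^\infty$. Thus
\[
|\DD(\theta_\xi*f)|\leq C\,{\bf1}_{\{|y|\leq CR^{-1/2}\}}*(1+|D_\lambda\cdot|)^{-2n},
\]
where $|\cdot|$ is now a Euclidean norm. The right side has $L^1$ norm at most $CR^{-n/2}{\sf m}^2=C{\sf AV}$. It is also bounded by $C{\sf A}$. Indeed, a translate of the small ball projects to a set of measure $O(R^{-(k+2)/2})$ in $G/\exp\fw$, and the second factor has integral $O(\prod_{E_i\in\fw}\lambda^{-w_i})$ on each fibre. Its $L^2$ norm is therefore at most $C{\sf A}{\sf V}^{1/2}$. The $\Theta_i$ commute with $\LL$, so \eqref{fol} gives
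\begin{equation}\label{ltwo}
\|\DD v_\xi\|_2+\|\DD u_\xi(t)\|_2+\lambda^{-1}\|\DD\partial_tu_\xi(t)\|_2\leq C_\DD\,{\sf A}{\sf V}^{1/2}.
\end{equation}

For fixed $g$, the map $(y,z)\mapsto\exp(y)\,g\exp(z)$ from $\fw\times\fv$ to $G$ preserves measure. Consider the function $e^{-i\xi(y)}v_\xi(\exp(y)\,g\exp(z))$ on the box $|y|\leq R^{-1/2}$, $|z_i|\leq\lambda^{-w_i}$, whose volume is comparable to ${\sf V}$. Its derivatives, normalized to the sides of the box, are combinations with bounded coefficients of functions $\DD v_\xi$. The same applies to $\DD u_\xi(t)$. By Sobolev's inequality and \eqref{ltwo},
\begin{equation}\label{sup}
\|v_\xi\|_\infty\leq C{\sf A},\qquad\|\DD u_\xi(t)\|_\infty\leq C_\DD{\sf A}.
\end{equation}

\medskip
{\bf Step 4.}\quad We show that each packet follows its abnormal curve. Let $\eta=\xi/R$ and $\delta=\lambda^{C_0\eps}R^{-1/2}$, with $C_0$ large. Let $|t|\leq t_0$. For large $\lambda$, $u_\xi(t)$ is supported in the control ball of radius $2t_0$.

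Write $\Ad_gY=\sum c_i(g)E_i$. Then $Y=\sum c_i\tilde E_i$, and so, as operators,
\[
h_Y=-iR^{-1}Y+iR^{-1/2}\sum c_i\Theta_i .
\]
Now $Y$ is $\lambda^{k+1}$ times a combination of admissible operators, and $\lambda^{k+1}\leq R^{1/2}$. By induction, $h_Y^l$ is $R^{-l/2}$ times a combination of admissible operators with coefficients bounded on $O$. By \eqref{ltwo}, the mass and the energy of $u_\xi(t)$ are therefore negligible outside ${\cal R}=\{|h_Y|\leq\delta\}$.

Next we examine the initial data. If $\eps$ is small, each point of $\supp(\theta_\xi*f)$ can be written as $g_1\exp(sX)g_2$, with $|g_1|\leq CR^{-1/2}$, $|s|\leq C\lambda^{\eps-1}$ and $g_2\in B$ close to $e$. Here we use that $\lambda^{-w_i}\leq\lambda^{-1/2}R^{-1/2}$ for $E_i\in\fw$. For such $s$, \eqref{shell} gives
\[
|h_Y(\exp sX)|=\Big|\sum_j\frac{s^j}{j!}\,\eta(U_{k+j})\Big|\leq\delta .
\]
Both $h_Y$ and $\Gamma_\eta$ are right $B$-invariant. So Proposition \ref{geom} i) shows that $|\Gamma'_\eta-\Gamma_\eta(e)|\leq C\delta$ on $\supp(\theta_\xi*f)$.

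Apply Lemma \ref{speed} with $\Psi=|\Gamma'_\eta-\Gamma_\eta(e)|/(C\delta)-1$, which satisfies $|\nabla\Psi|\leq1$ on ${\cal R}$ by Proposition \ref{geom} i). Integrating $\partial_tu_\xi$ in time, we find that $u_\xi(t)$ is negligible in $L^2$ outside the tube
\[
{\cal T}_\xi=\{g\in O:\ |\Gamma_\eta(g)-\Gamma_\eta(e)|\leq C\delta\}.
\]
By \eqref{sup}, the Euclidean gradient of $u_\xi(t)$ is $O(\lambda^C)$. After doubling the constant in ${\cal T}_\xi$, the function $u_\xi(t)$ is therefore pointwise negligible outside the tube. By \eqref{sub} and \eqref{sup}, so is $v_\xi$.

\medskip
{\bf Step 5.}\quad Let $g\in S$. For $\xi\in\Xi$ we have $\|\eta|_\fv\|\leq\delta$, by \eqref{shell}. By Proposition \ref{geom} ii), the set of $\xi\in\Xi$ with $g\in{\cal T}_\xi$ has measure at most $CR^n\delta^{n-1}$. From \eqref{mass} and \eqref{sup} we get
\[
\sup_S|v|\leq C\lambda^{C\eps}{\sf A}R^{(n+1)/2}.
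\]
The weights occurring in $\fw$ are $k+2,\dots,2k+2$, once each, and $2k+3$, which occurs $n-2k-3$ times. Hence
\[
{\sf A}R^{(n+1)/2}=R^{-(n-2k-4)/2}\prod_{j=k+2}^{2k+2}R^{1/2}\lambda^{-j}=\lambda^{-\nu}.
\]
Since $\|\theta*f\|_p^p\leq C{\sf m}^2$, we conclude that
\[
c\,{\sf m}^2\leq\int_S|v|^2\leq\big(\sup_S|v|\big)^{2-p}\|v\|_p^p\leq C\lambda^{(C\eps-\nu)(2-p)}\,\|F_\lambda(\LL)\|_{L^p\to L^p}^p\,{\sf m}^2 .
\]
It remains to choose $\eps$ with $C\eps<\nu-\nu'$.
\end{proof}

\section{The Cartan group}\label{cartan}

For $n=5$, the only group satisfying the assumptions of Section \ref{abn} is the Cartan group, with basis $X_1$, $X_2$, $X_3=[X_1,X_2]$, $X_4=[X_1,X_3]$, $X_5=[X_2,X_3]$. Here \eqref{nu} gives only $\nu=2$. We gain one more power from the dispersion of the ground state.

\begin{prop}\label{car}
On the Cartan group, the conclusion of Proposition \ref{lower} holds with $\nu'=3$.
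\end{prop}
\begin{proof}
For $\zeta\in\R^2\setminus\{0\}$ and $\sigma\in\R$, put $\rho=|\zeta|$. Let $\pi$ be the representation on $L^2(\R)$ given by
\[
\pi\big(\zeta_1X_1+\zeta_2X_2\big)=\rho\,\partial_y,\qquad\pi\big(\zeta_1X_2-\zeta_2X_1\big)=i\rho\,(\sigma+\rho y^2/2).
\]
Then $\pi(X_3)=i\rho y$, $\pi(X_4)=i\zeta_1$, $\pi(X_5)=i\zeta_2$, and $\pi(\LL)=-\partial_y^2+(\sigma+\rho y^2/2)^2$. The lowest eigenvalue is simple and has the form $E=\rho^{2/3}\mu(\sigma\rho^{-1/3})$, where $\mu$ is positive, analytic and tends to $+\infty$ at $\pm\infty$ (see \cite{Mo}). The normalized positive eigenfunction $\phi$ is a Schwartz function depending smoothly on $(\rho,\sigma)$.

The curve $E=1$ is parametrized injectively by $s\mapsto(\mu(s)^{-3/2},s\mu(s)^{-1/2})$. Its first coordinate is positive and tends to $0$ at both ends, so it is not contained in a line. By analyticity it has a point with nonzero curvature and $\partial_\sigma E\neq0$. For a suitable quadratic polynomial $h$, the function $\Phi=h(E)$ then has nondegenerate Hessian and $\partial_\sigma\Phi\neq0$ at this point. Let $a(\rho,\sigma)$ be a nonzero smooth cutoff to a small neighbourhood of it, and put
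\[
K_\lambda(g)=\iint a\,e^{i\lambda\Phi}\pair{\pi(g)\phi}{\phi}\,d\sigma\,d\zeta .
\]
In exponential coordinates $g=(x,x_3,z)\in\R^2\times\R\times\R^2$, with $\alpha=\zeta\cdot x/\rho$ and $\beta=(\zeta_1x_2-\zeta_2x_1)/\rho$,
\[
\pair{\pi(g)\phi}{\phi}=\int e^{i[\zeta\cdot z+\rho x_3y+\beta(\sigma+\rho y^2/2+\rho\alpha^2/24)]}\,\phi(y+\tfrac\alpha2)\,\phi(y-\tfrac\alpha2)\,dy .
\]
Integration by parts shows that $K_0$ is a Schwartz function. Let $F_\lambda$ be $e^{i\lambda h}$ times a fixed cutoff equal to $1$ on $E(\supp a)$. By the Plancherel theorem, $K_\lambda=F_\lambda(\LL)K_0$ and $\|K_\lambda\|_2=\|K_0\|_2>0$. Since $\|K_\lambda\|_2^2\leq\|K_\lambda\|_\infty^{2-p}\|K_\lambda\|_p^p$, it suffices to prove that $\|K_\lambda\|_\infty\leq C\lambda^{-3}$.

The amplitude decays rapidly in $(y,\alpha)$, and the $\sigma$-derivative of the total phase is $\lambda\partial_\sigma\Phi+\beta$. So $K_\lambda(g)$ is negligible unless $|x|\sim\lambda$. Rotating $x$ and $z$ together, we may assume that $x=(0,r\lambda)$ with $r\sim1$.

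Substitute $\zeta_2=w/\lambda$, which produces a factor $\lambda^{-1}$, and replace $y$ by $y/\rho$. Then $\alpha=rw/\rho$, so we may insert a cutoff to $|w|\leq\lambda^{1/2}$. As $\rho^2=\zeta_1^2+w^2/\lambda^2$, the phase equals
\[
\lambda\Phi(|\zeta_1|,\sigma)\pm r\lambda\sigma+\zeta_1z_1+\frac{wz_2}\lambda+x_3y+\frac{r\lambda}{2\zeta_1}\Big(y^2+\frac{r^2w^2}{12}\Big),
\]
up to a term whose derivatives are bounded by polynomials in $(y,w)$, uniformly in $\lambda$ and $g$. We absorb this term into the amplitude. The amplitude and its derivatives in $(\zeta_1,\sigma)$ remain bounded in the Schwartz space of the variables $(y,w)$.

The integral in $(y,w)$ is now a Fresnel integral. It gives a factor $\lambda^{-1}$, an additional phase which is linear in $\zeta_1$, and an amplitude with bounded derivatives in $(\zeta_1,\sigma)$. For each sign of $\zeta_1$, the remaining phase is $\lambda\Phi(|\zeta_1|,\sigma)$ plus a linear function. The Hessian of $\Phi$ is nondegenerate, so this last integral gives a third factor $\lambda^{-1}$.
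\end{proof}

\section{The classification}\label{class}

\begin{proof}[Proof of Theorem \ref{main}]
Part i) follows from Theorem \ref{pos} and the bound $\vs(\LL)\geq n/2$ of \cite{MMN}. The last assertion is Proposition \ref{example}, whose group has $\dim\g_3=2$.

Suppose that $\g$ is not almost abelian. By Lemma \ref{cone}, neither is $\g_0$. Let $k$ and $\nu$ be the numbers attached to $\g_0$, so that $0\leq k\leq(n-4)/2$ by \eqref{indep}. The norm $\|\cdot\|_{[s]}$ is dilation invariant. So if \eqref{mih} holds for $\LL$ and some $p<2$, Lemma \ref{contr} and Proposition \ref{lower} give
\begin{equation}\label{pspec}
s\geq\nu\,(2/p-1).
\end{equation}
Letting $p\to1$ we obtain $\vs(\LL)\geq\nu$. For $n=5$, Proposition \ref{car} gives in the same way $\vs(\LL)\geq3$.

For $n=6$ and $k=0$ we have $\nu=7/2$. For $n=6$ and $k=1$, the algebra $\g_0$ has the basis $X,U_0,\dots,U_3,Z$, and adding a multiple of $U$ to $X$ makes $U_4=0$. With \eqref{rel}, these are the relations of the positive root spaces of $G_2$, which is the excluded case.

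For $n=7$, $\nu$ equals $5$ or $9/2$. Finally, $\nu$ is a concave function of $k$, so
\[
\nu\geq\min\Big\{\frac{3n-11}2,\ \frac{(n-2)^2}8\Big\}.
\]
The right side is at least $(n+1)/2$ for $n\geq8$, and equals $(3n-11)/2$ for $n\geq12$.
\end{proof}

{\em Remark:}\quad By \eqref{pspec}, Proposition \ref{car} and duality, in case ii) the condition $s>n|1/p-1/2|$ is insufficient for \eqref{mih} at every single exponent $p\neq2$.

\smallskip
{\em Remark:}\quad Some restriction on $n$ is necessary: ${\mathfrak{su}}(2)$ is not almost abelian, yet the standard sub-Laplacian on $SU(2)$ has threshold $3/2$ \cite{CS}. We have not determined whether the threshold equals $3$ in the excluded six-dimensional case, nor its exact value in case ii).

\end{document}
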